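\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\bA{\mathbb{A}}
\def\fa{\mathfrak{a}}
\def\fp{\mathfrak{p}}
\def\scH{\mathscr{H}}
\def\scU{\mathscr{U}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\ocon}{\overline{con}}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}

\title{A converse to Bernstein's uniform admissibility theorem}
\author{Claude}
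\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A totally disconnected locally compact group is \textit{uniformly admissible} if each of its Hecke algebras satisfies a polynomial identity. We prove that every compactly generated uniformly admissible group has an open subgroup of finite index which acts properly and cocompactly on a product of a Euclidean space, trees and Bruhat--Tits buildings. This subgroup has a commutative Hecke algebra. As a consequence we classify the compactly generated, topologically simple, uniformly admissible groups.
\end{abstract}

\section*{Introduction}

Let $G$ be a totally disconnected locally compact (t.d.l.c.) group and let $K$ be a compact open subgroup. The \textit{Hecke algebra} $\scH(G,K)$ governs the spaces $\pi^K$ of $K$-fixed vectors in the irreducible unitary representations $\pi$ of $G$. It is commutative exactly when $\dim\pi^K\leq 1$ for all $\pi$, and it satisfies a polynomial identity exactly when
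$$
\sup_\pi\,\dim\pi^K<\infty.
$$
The group is \textit{uniformly admissible} if this supremum is finite for every $K$. Bernstein \cite{Be} proved that reductive groups over non-archimedean local fields are uniformly admissible, and hence of type~I. His theorem is one of the foundations of their harmonic analysis, and one would like to know which other groups satisfy it.

For the parabolic Hecke algebras $\scH^I$ of a Coxeter system $(W,S)$, commutativity was settled by Abramenko, Parkinson and Van Maldeghem \cite{APV}. If $W$ is infinite and irreducible then $\scH^I$ is commutative exactly when $W$ is affine and $I$ is the complement of a special vertex. There the Coxeter group is part of the data. We show that for a compactly generated group $G$ the polynomial identities alone produce an affine Coxeter group, a Euclidean building of that type, and a commutative algebra built from those listed in \cite{APV}.

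The known results fall into three groups. Suppose first that $G$ is \textit{discrete}. Then $G$ is uniformly admissible if and only if it is virtually abelian, by work of Isaacs and Passman \cite{IP} and Thoma \cite{Th}.

Next suppose that $G$ is a closed nonamenable group acting minimally on a locally finite \textit{tree}. Then uniform admissibility implies $2$-transitivity on the ends, by Caprace, Kalantar and Monod \cite{CKM}, following Nebbia \cite{Ne} and Houdayer and Raum \cite{HR}. This holds under the weaker hypothesis of type~I, and \cite{CKM} also treats hyperbolic groups with a cocompact lattice. Houdayer and Morando \cite{HM} have recently proved the opposite implication for trees, settling Nebbia's conjecture.

Finally suppose that some $\scH(G,K)$ is \textit{commutative}. Groups acting on buildings are treated by L\'ecureux \cite{Le} and by Caprace and Ciobotaru \cite{CC}. Monod \cite{Mo1} showed that $G$ always has a cocompact amenable subgroup. Using \cite{CM}, he deduced a classification for groups acting cocompactly on a geodesically complete, locally compact CAT(0) space (see also \cite{Mo2}).

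Thus, apart from the discrete case, the existing classifications start from an action on a nonpositively curved or hyperbolic space. We assume no action, and construct the space from the Hecke algebras. In particular we show that the only noncompact, compactly generated, topologically simple groups that are uniformly admissible are those covered by \cite{Be} and \cite{HM}.

The paper is arranged as follows. Section~\ref{sect:1} contains the definitions and the results that we quote. In Section~\ref{sect:2} we state the main theorem (Theorem~\ref{thm:main}) and derive three consequences of the polynomial identities: parabolic subgroups are cocompact, Levi subgroups inherit the hypothesis, and some cocompact subgroup has a nontrivial real character. The first is inspired by the linear identity method for group rings \cite{Pa}, the second adapts the positive elements of \cite{BK}, and the third uses Furstenberg's irreducible cones \cite{Fu}. In Section~\ref{sect:3} we use them to construct a maximal torus, roots, a Tits system, and finally the building. The roots are modelled on those of Willis \cite{W2}, and the argument for the Moufang property is that of \cite{CM} and \cite{Ra}. The appendix contains two lemmas on general t.d.l.c.\ groups.

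\section{Definitions}\label{sect:1}

Homomorphisms and actions of topological groups are continuous, and \textit{bounded} means relatively compact. A compactly generated t.d.l.c.\ group is second countable modulo a compact normal subgroup. Our results are unaffected by passing to this quotient, and so we assume that all t.d.l.c.\ groups are second countable.

\subsection{Hecke algebras and polynomial identities}

Write $e_K$ for the Haar probability measure of a compact subgroup $K$, and identify $g\in G$ with its Dirac measure. For $K$ compact and open, $\scH(G,K)$ is the complex span of the measures $e_Kge_K$ under convolution. It has the usual involution, and $xx^*\neq0$ whenever $x\neq 0$. Total mass is a homomorphism $\varepsilon:\scH(G,K)\to\CC$.

An algebra is \textit{PI} if it satisfies a nonzero polynomial identity, which may be taken multilinear. Let $\St_{2n}=\sum_{\sigma}\mathrm{sgn}(\sigma)x_{\sigma(1)}\cdots x_{\sigma(2n)}$. It follows from the Amitsur--Levitzki theorem that $\scH(G,K)$ satisfies $\St_{2n}$ if and only if $\dim\pi^K\leq n$ for every irreducible unitary $\pi$, and that $\scH(G,K)$ is PI if and only if this holds for some $n$ (see \cite{Go}, \cite{HM}). We need the following theorems of Posner, Rowen and Procesi on unital $\CC$-algebras (see \cite{Ro}).
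\begin{enumerate}
\item[(R1)] Inverting the nonzero central elements of a prime PI algebra gives a central simple algebra of finite dimension over its centre. A central simple algebra satisfying $\St_{2n}$ has dimension at most $n^2$ over its centre.
\item[(R2)] Every nonzero ideal of a semiprime PI algebra contains a nonzero central element.
\item[(R3)] A finitely generated PI algebra has finitely many minimal prime ideals.
\end{enumerate}

\subsection{Parabolic subgroups}

For $a\in G$ the \textit{contraction}, \textit{parabolic} and \textit{Levi subgroups} are
$$
\con(a)=\{x\mid a^nxa^{-n}\to1\text{ as }n\to\infty\},\qquad
\pa(a)=\{x\mid \{a^nxa^{-n}\}_{n\geq0}\text{ is bounded}\},
$$
and $\lev(a)=\pa(a)\cap\pa(a^{-1})$. They are unchanged if $a$ is replaced by a positive power. Write $\ocon(a)$ for the closure of $\con(a)$.

For a compact open subgroup $V$ let $V_{\pm}=\bigcap_{n\geq0}a^{\pm n}Va^{\mp n}$ and $V_0=V_+\cap V_-$. Then $V$ is \textit{tidy above} for $a$ if $V=V_+V_-$, and \textit{tidy} if moreover the two groups $\bigcup_{n\geq0}a^{\pm n}V_\pm a^{\mp n}$ are closed. We use the following facts from \cite{W1}, \cite[\S2]{W2} and \cite[\S3]{BW}. They hold for any automorphism, and so also inside any closed subgroup normalised by~$a$.
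\begin{enumerate}
\item[(W1)] If $V$ is compact open then $\bigcap_{j=0}^la^jVa^{-j}$ is tidy above for some $l$.
\item[(W2)] $\pa(a)$ is closed, $\con(a)$ is normal in it, and $\pa(a)=\con(a)\lev(a)$.
\item[(W3)] The closure $\nub(a)$ of $\con(a)\cap\lev(a)$ is compact, and each neighbourhood of it contains a tidy subgroup. If $U$ is tidy then $U\cap\pa(a)=U_-$ and $U\cap\pa(a^{-1})=U_+$.
\end{enumerate}
Let $U$ be tidy. The closed group $\bigcup a^{-n}U_-a^n$ contains $\con(a)$ and meets $\lev(a)$ in $U_0$. This gives the following.
\begin{enumerate}
\item[(W4)] $\ocon(a)$ is the increasing union of the groups $a^{-n}(U\cap\ocon(a))a^n$. Also $\ocon(a)\cap\lev(a)\subseteq U_0$ and $U_-=U_0(U\cap\ocon(a))$. In particular $\pa(a)/\ocon(a)$ is the quotient of $\lev(a)$ by a compact normal subgroup.
\item[(W5)] If $\ocon(a)$ is compact then $\pa(a)=\lev(a)$ and $\pa(a^{-1})$ is open. Otherwise conjugation by $a^{-1}$ multiplies Haar measure on $\ocon(a)$ by an integer greater than $1$.
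\item[(W6)] If $D\subseteq\pa(a)$ is compact then $\bigcup_{n\geq0}a^nDa^{-n}$ is bounded.
\end{enumerate}
The element $a$ is \textit{uniscalar} if $\ocon(a)$ and $\ocon(a^{-1})$ are compact. In this case $\pa(a)=\lev(a)$ is open and $a$ normalises $U$. We call $a$ \textit{almost central} if $\lev(a)=G$.

\subsection{Tori}\label{sect:tori}

By a \textit{torus} of rank $r$ we mean a t.d.l.c.\ group $F$ having a compact open normal subgroup $F_c$ with $A=F/F_c\cong\ZZ^r$. The subgroup $F_c$ is characteristic. Suppose that $F$ is closed in $G$. For $b\in F$ the groups $\con(b)$, $\pa(b)$ and $\lev(b)$ depend only on the image of $b$ in $A$, and so they are normalised by $F$. We often identify $b$ with this image and write $A$ additively. If $x$ normalises $F$ then $b^nxb^{-n}x^{-1}$ has image $n(b-x\cdot b)$ in $A$, and so
\begin{equation}\label{eq:fix}
x\in\pa(b)\iff x\cdot b=b\text{ in }A\iff x\in\lev(b).
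\end{equation}

Let $\fa=A\otimes\RR$. For a closed rational polyhedral cone $\sigma\subseteq\fa$ define
$$
P_\sigma=\bigcap_{b\in A\cap\sigma}\pa(b),\qquad\text{and put}\qquad L_F=P_{\fa}=\bigcap_{b\in F}\lev(b).
$$
By (W6) we have $\pa(b)\cap\pa(c)\subseteq\pa(b+c)$. Hence it suffices to intersect over generators of $\sigma$, and $P_\sigma\cap P_\tau=P_{\sigma+\tau}$.

If $J$ is a closed subgroup normalised by $F$, let $\delta_J(b)$ be the factor by which conjugation by $b$ multiplies Haar measure on $J$. Then $\delta_J:A\to\QQ_{>0}$ is a homomorphism, and $\delta_J(b)\leq1$ if $J\subseteq\pa(b)$.

\begin{lemma}\label{lem:walls}
Let $\Psi$ be the set of nonzero maps $v_p\circ\delta_J:A\to\ZZ$, with $J$ as above and $v_p$ a $p$-adic valuation. Then $\Psi$ is finite. If $b,c\in A$ and $\con(b)\not\subseteq\pa(c)$ then $\rho(b)<0<\rho(c)$ for some $\rho\in\Psi$.
\end{lemma}

\begin{proof}
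Fix a compact open subgroup $V$ and put $V'=bVb^{-1}$. Then
$$
\delta_J(b)=[J\cap V':J\cap V\cap V']\,/\,[J\cap V:J\cap V\cap V'],
$$
and these indices are at most $[V':V\cap V']$ and $[V:V\cap V']$. Letting $b$ run over a basis of $A$, we see that there are finitely many maps $\delta_J$. So $\Psi$ is finite.

Let $Q=\ocon(b)$ and let $J$ be the closure of $\con(c^{-1})\cap Q$. If $J$ is compact then $\pa(c)\cap Q$ is open in $Q$ by (W5). Since it is normalised by $b$, it then contains $\con(b)$. So suppose that $J$ is not compact. By (W4) we have increasing unions $J=\bigcup c^nJ_1c^{-n}=\bigcup b^{-m}J_2b^m$, with $J_1$ and $J_2$ compact open in $J$. Thus $\delta_J(c)$ and $\delta_J(-b)$ are integers greater than $1$. Every $b^{-m}J_2b^m$ is a subgroup of finite index in some $c^nJ_1c^{-n}$. Hence any prime $p$ dividing $\delta_J(-b)$ divides $\delta_J(c)$, and we take $\rho=v_p\circ\delta_J$.
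\end{proof}

A \textit{cell} is the closure of a component of $\fa\setminus\bigcup_{\rho\in\Psi}\ker\rho$. If $C$ is a cell and $b\in A\cap C$ then $\con(b)\subseteq P_C\subseteq\pa(b)$ by the lemma. So (W2) gives
\begin{equation}\label{eq:levi}
P_C=\con(b)\,P_{C+\RR b}.
\end{equation}

\subsection{Buildings}

For buildings and Tits systems see \cite{AB}. Euclidean buildings carry their complete apartment system, whose apartments correspond bijectively to those of the spherical building at infinity. A tree without leaves is a Euclidean building of dimension $1$. An action is \textit{strongly transitive} if it is transitive on pairs consisting of an apartment and one of its chambers.

A thick irreducible spherical building of rank at least $2$ is \textit{Moufang} if the following holds for each half-apartment. The group fixing all chambers on its interior panels (the \textit{root group}) is transitive on the apartments containing it. A spherical building is \textit{compact} if the vertices of each type carry a compact Hausdorff topology, and the set of chambers is closed in the product of these spaces. We quote two theorems.
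\begin{enumerate}
\item[(B1)] \cite[Theorem~3.28]{KM} A t.d.l.c.\ group acting properly and transitively on a connected locally finite graph quasi-isometric to a tree acts properly and cocompactly on a locally finite tree.
\item[(B2)] \cite[Theorem~1.1]{GKVW} An infinite, compact, totally disconnected, irreducible Moufang building $\Delta$ of rank at least $2$ is the building at infinity, with its usual topology, of a thick locally finite Bruhat--Tits building $X$. Each automorphism of $\Delta$ is induced by a unique automorphism of $X$. Such an $X$ belongs to an absolutely almost simple algebraic group over a non-archimedean local field (see \cite[Chapter~28]{We}).
\end{enumerate}

\section{Uniformly admissible groups}\label{sect:2}

\subsection{Statement of results}

\begin{thm}\label{thm:main}
Let $G$ be a compactly generated, uniformly admissible t.d.l.c.\ group. Then there are an open subgroup $G_0$ of finite index, a surjective homomorphism $\psi:G_0\to\ZZ^d$, and a type preserving action of $G_0$ on a thick locally finite Euclidean building $X=X_1\times\cdots\times X_m$ (with $d,m\geq0$) such that
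\begin{enumerate}
\item[(a)] each $X_i$ is either a tree, or the Bruhat--Tits building of an absolutely almost simple group of rank at least $2$ over a non-archimedean local field, and
\item[(b)] $\ker\psi$ acts properly and strongly transitively on $X$.
\end{enumerate}
In particular $G_0$ acts properly and cocompactly on $\RR^d\times X$.
\end{thm}

Thus the polynomial identities force a commutative Hecke algebra, up to finite index.

\begin{thm}\label{thm:comm}
In the situation of Theorem~\ref{thm:main}, let $K_0$ be the stabiliser in $\ker\psi$ of a special vertex of $X$. Then
$$
\scH(G_0,K_0)\cong\scH^{I_1}\otimes\cdots\otimes\scH^{I_m}\otimes\CC[\ZZ^d].
$$
Here $\scH^{I_i}$ is the parabolic Hecke algebra of the affine Coxeter system of $X_i$, specialised at the parameters of $X_i$, and $I_i$ is the complement of a special vertex. In particular $(G_0,K_0)$ is a Gelfand pair.
\end{thm}

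\begin{cor}\label{cor:simple}
A noncompact, compactly generated, topologically simple t.d.l.c.\ group is uniformly admissible if and only if it is isomorphic to one of the following:
\begin{enumerate}
\item[$\bullet$] the quotient of $\mathbf{G}(k)$ by its centre, where $\mathbf{G}$ is a simply connected, absolutely almost simple, isotropic group over a non-archimedean local field $k$;
\item[$\bullet$] a closed group of automorphisms of a thick locally finite tree, acting $2$-transitively on its ends.
\end{enumerate}
\end{cor}

\begin{remark}
Open subgroups inherit uniform admissibility, so an arbitrary uniformly admissible group is a directed union of open subgroups as in Theorem~\ref{thm:main}. The proof uses identities in $\scH(G,K)$ for arbitrarily small $K$. It does not decide whether an identity for a single $K$ would suffice, or whether it is enough that every $\pi^K$ is finite dimensional.
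\end{remark}

\subsection{Initial observations}

Let $\scU$ be the class of compactly generated t.d.l.c.\ groups which are uniformly admissible modulo some compact normal subgroup. Parabolic and Levi subgroups are the preimages of those of such a quotient. A \textit{generating set for $(G,K)$} is a compact generating set $\Theta=\Theta^{-1}=K\Theta K$ containing $K$. We put $\Theta^0=K$.

\begin{prop}\label{prop:cocompact}
Let $G$ be uniformly admissible, let $\Theta$ be a generating set for $(G,K)$, and suppose that $\scH(G,K)$ satisfies $\St_{2n}$. Then $G=\Theta^{n^2}\pa(a)$ for all $a\in G$. In particular, every parabolic subgroup of a group in $\scU$ is cocompact.
\end{prop}

\begin{proof}
We prove this for $P=\pa(a^{-1})$. Suppose that $G\neq\Theta^{n^2}P$. Then the sets $\Theta^iP$ with $0\leq i\leq n^2$ increase strictly. Put $t_0=1$, choose $t_i\in\Theta^i\setminus\Theta^{i-1}P$ for $1\leq i\leq n^2$, and let $s_i=e_Kt_ie_K$.

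By (W1) there is a subgroup $V$, tidy above for $a$, with $tVt^{-1}\subseteq K$ for all $t\in\Theta^{n^2}$. The finitely many measures $e_Kt$ with $t\in\Theta^{n^2}$ lie in $\scH(G,V)$, and each $s_i$ is a positive combination of them. Let $R$ be the unital $*$-subalgebra of $\scH(G,V)$ generated by these measures and by $T=e_Vae_V$. It is finitely generated and PI. It is semiprime, because $xRx=0$ implies that $(xx^*)^2=0$ and so $x=0$.

Let $\fp\subseteq\ker\varepsilon$ be a minimal prime of $R$. By (R3) and (R2) there is a central element $z\notin\fp$ lying in all the other minimal primes, and so $z\fp=0$. Let $D$ be the central simple algebra obtained from $R/\fp$ by (R1). Then $e_KDe_K$ is central simple and satisfies $\St_{2n}$, so the $n^2+1$ elements $s_i$ are linearly dependent over the centre of $R/\fp$. Lift the coefficients of a dependence to $R$ and multiply them by $z$. We obtain central elements $c_i\in R$, not all zero, with $\sum s_ic_i=0$ and with $c_i\notin\fp$ whenever $c_i\neq0$. Therefore
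\begin{equation}\label{eq:linear}
\sum_is_iT^mc_i=0\qquad\text{for all }m\geq1.
\end{equation}

By Lemma~\ref{lem:tidy}(i) there is a compact set $E$, independent of $m$, such that each $e_KtT^mc_i$ is supported in $Kta^mE$. Suppose that $Kta^mE$ meets $Kt'a^mE$ for infinitely many $m$. For these $m$ there are $k_m\in K$ with $a^{-m}(t'^{-1}k_mt)a^m\in EE^{-1}$. By Lemma~\ref{lem:tidy}(iii) we have $t'^{-1}kt\in P$ for any limit point $k$ of $(k_m)$, and so $KtP=Kt'P$.

Now let $i$ be largest with $c_i\neq0$. Let $s_i'$ be the part of $s_i$ supported outside $\Theta^{i-1}P$, with $s_0'=s_0$. It is a nonzero positive measure lying in $R$. For large $m$ the previous paragraph shows that the support of $s_i'T^mc_i$ is disjoint from that of the remainder of the sum (\ref{eq:linear}). Hence $s_i'T^mc_i=0$. But $\varepsilon(s_i'T^m)>0$ and $c_i$ is a central element outside the prime ideal $\fp$. This is a contradiction.
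\end{proof}

\begin{prop}\label{prop:levi}
If $G\in\scU$ and $a\in G$ then $\lev(a)\in\scU$.
\end{prop}

\begin{proof}
We may assume that $G$ is uniformly admissible. Put $L=\lev(a)$ and $J=\ocon(a)$. The cocompact subgroup $\pa(a)$ is compactly generated, and hence so is $L$, by (W4). The group $\nub(a)$ is normal in $L$. So by (W3) it suffices to show that $\scH(L,U_0)$ is PI whenever $U$ is tidy for $a$.

Let $U'=U\cap\ocon(a^{-1})$. By (W4) we have $e_U=e_{U'}e_{U_0}e_{U\cap J}$. For $y\in\scH(L,U_0)$ let $\iota(y)$ be the image of the measure $e_Uy$ on $G/J$. If $z,z'\in L$ and $UzJ=Uz'J$ then $U_0z=U_0z'$, by (W3) and (W4). Thus $\iota$ is injective.

Call $z\in L$ \textit{positive} if $zU'z^{-1}\subseteq U$, and write $t_z=e_{U_0}ze_{U_0}$. Since $J$ fixes every point of $LJ/J$, for positive $z$ we have
$$
e_Uze_U\cdot\iota(y)=\iota(t_zy).
$$
Hence if $\scH(G,U)$ satisfies $\St_{2n}$ then $\St_{2n}(t_{z_1},\ldots,t_{z_{2n}})=0$ whenever all $z_i$ are positive.

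Now let the $z_i\in L$ be arbitrary. By (W4) the elements $a^{-m}z_i$ are positive for large $m$. Conjugation by $a$ has finite orbits on $L/U_0$, so we can also arrange that $a^m$ commutes with every $t_{z_i}$. Since $t_{a^{-m}z_i}=a^{-m}t_{z_i}$, we get $a^{-2nm}\St_{2n}(t_{z_1},\ldots,t_{z_{2n}})=0$. The result follows by multilinearity.
\end{proof}

These two propositions say nothing if every element of $G$ lies in a compact subgroup. The next one shows that this happens only when $G$ is compact. Recall that a subgroup is \textit{commensurated} if it is commensurable with all of its conjugates.

\begin{prop}\label{prop:character}
Let $G$ be compactly generated and let $\scH(G,K)$ be PI. Let $O\supseteq K$ be a commensurated subgroup of infinite index. Then there is a function $f:G/O\to\RR_{>0}$, a closed cocompact subgroup $Q$, and a nontrivial homomorphism $\theta:Q\to\RR_{>0}$ such that $f(qy)=\theta(q)f(y)$ for all $q\in Q$ and $y\in G/O$.
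\end{prop}

\begin{proof}
Write $\scH=\scH(G,K)$ and $Y=G/O$, with base point $o$. Choose a generating set $\Theta$ for $(G,K)$ such that the finite set $\Theta o$ is $O$-invariant. Then $Y$ is an infinite connected locally finite graph in which $g\Theta o$ is the unit ball about $go$. There is a probability measure $\mu\in\scH$ with support $\Theta$ whose image under $g\mapsto g^{-1}o$ is uniform on $\Theta o$.

Let $\cC$ be the cone of functions $f\geq0$ on $Y$ whose average over the unit ball about $y$ is $2f(y)$ for every $y$. Its base $\{f\in\cC\mid f(o)=1\}$ is compact for pointwise convergence. It is nonempty, because it contains every limit point of $\Gamma(\cdot,y)/\Gamma(o,y)$ as $y\to\infty$. Here $\Gamma=\sum2^{-j}p_j$, and the $p_j$ are the transition probabilities of the averaging operator. The nonzero elements of $\cC$ are strictly positive and unbounded. By the maximum principle none of them takes only finitely many values.

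Choose a minimal nonzero closed convex $G$-invariant subcone $\cC_0$, and let $\Omega$ be the closure of the set of extreme points of its base. The group $G$ acts on $\Omega$ by translating and renormalising. This action is minimal, since by Milman's theorem any nonempty closed invariant subset contains all the extreme points. If some $K$-orbit in $\Omega$ is open then $\Omega$ is a single $G$-orbit $G/Q$, and we are done: $\theta$ is nontrivial because $Q$ has finitely many orbits on $Y$. So assume that no $K$-orbit is open.

Let $G$ act linearly on the complex measures on $\Omega$ by sending the Dirac mass at $f$ to $f(g^{-1}o)$ times the Dirac mass at the renormalisation of $gf$. The barycentre map to functions on $Y$ is then equivariant. The algebra $\scH$ acts by weak$^*$ continuous operators on the infinite dimensional space $M$ of $K$-invariant measures. The element $\Pi=\mu/2$ preserves positivity and total mass. Let $\nu\in M$ be extreme among the $\Pi$-fixed probability measures in $M$. Let $\varphi(x)$ be the total mass of $x\nu$, and put $\Pi_j=(\Pi+\cdots+\Pi^j)/j$. We make four observations.

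(1) \textit{For $x\in\scH$ we have $\Pi_jx\nu\to\varphi(x)\nu$.} We may assume that $x$ is a positive measure. Then $x$ is dominated by a multiple of a power of $\Pi$. So each limit point of $\Pi_jx\nu$ is $\Pi$-fixed and dominated by a multiple of $\nu$. By extremality it is a multiple of $\nu$.

(2) \textit{The ideal $I=\{x\mid\varphi(\scH x\scH)=0\}$ has finite codimension.} By (1) we have $\varphi(x\Pi_jy)\to\varphi(x)\varphi(y)$, and so $I$ is prime. If $z$ is central modulo $I$ then
$$
\varphi(xz)=\varphi(xz\Pi_j)=\varphi(x\Pi_jz)\to\varphi(x)\varphi(z),
$$
and so $z\equiv\varphi(z)$ modulo $I$. Thus $\scH/I$ has centre $\CC$, and (R1) applies.

(3) \textit{The space $\scH\nu$ is dense in $M$.} Let $f$ be an extreme point of the base of $\cC_0$. By minimality of $\cC_0$ there are positive combinations of translates of $\nu$ whose barycentres tend to $f$. Since $f$ is extreme, these measures tend to the Dirac mass at $f$. Now apply $e_K$.

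(4) \textit{If $x\in\scH$ has finite rank on $M$ then $xM=0$.} Otherwise the open set of points $\omega$ whose Dirac mass is not killed by $x$ is nonempty, and so contains infinitely many $K$-orbits. Let $E$ be the support of $x$. Each set $E^{-1}E\omega$ is a finite union of $K$-orbits. So we can choose infinitely many such $\omega$ with the sets $E\omega$ pairwise disjoint, and $x$ has infinite rank.

Let $p(x_1,\ldots,x_l)$ be a nonzero multilinear polynomial of least degree whose values on $I$ all annihilate $M$. By (2) and (3) we have $IM\neq0$, and so $l\geq2$. After renumbering the variables,
$$
p=p'(x_1,\ldots,x_{l-1})\,x_l+\sum_i\lambda_iu_ix_lw_i,
$$
where $p'\neq0$, the $\lambda_i$ are scalars, and $u_i,w_i$ are words in $x_1,\ldots,x_{l-1}$ with $w_i$ nonempty. Take $x_1,\ldots,x_{l-1},y\in I$, put $x_l=y\Pi_j$, and apply $p$ to $\nu$. By (1) we have $\Pi_jw_i\nu\to\varphi(w_i)\nu=0$. Therefore $p'(x_1,\ldots,x_{l-1})$ annihilates $I\nu$. It has finite rank on $M$ by (2) and (3), and so it annihilates $M$ by (4). This contradicts the choice of $p$.
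\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:3}

Let $G$ be compactly generated and uniformly admissible, and fix $K$, $\Theta$ and $n$ as in Proposition~\ref{prop:cocompact}. For a torus $F$ in $G$ the group $L_F$ is obtained by passing to a Levi subgroup finitely many times, and so $L_F\in\scU$.

The proof consists of six claims. The first two produce a maximal torus. The third attaches a tree to each root, and the fourth assembles these trees into a Tits system. The last two pass from the resulting spherical building to the Euclidean building.

\bigskip

\noindent\textbf{Claim 1:} \textit{Let $F$ be a torus in $G$ and let $C$ be a cell. There is $b\in A$ in the interior of $C$ with $\pa(b)=P_C$ and $\lev(b)=L_F$. Moreover $\dim\Hom(L_F,\RR)\leq|\Theta^{2n^2+1}/K|$.}

\begin{proof}
Let $A^+$ be the set of points of $A$ in the interior of $C$, and put $P=P_C$. For $b\in A^+$ we have $P=\con(b)L_F$ by (\ref{eq:levi}).

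We first show that $P$ has finite index in $\pa(b)$. Let $c\in A^+$, write $kb=c+c'$ with $k\geq1$ and $c'\in A\cap C$, and let $J$ be the closure of $\con(c)\cap\lev(b)$. Then $\delta_J(b)=1$. Also $\delta_J(c')\leq1$, because $J\subseteq P$. So $\delta_J(c)\geq1$, and $J$ is compact by (W5). The same applies to $-c$, and so $c$ is uniscalar in $\lev(b)$. Hence the group $\lev(b)\cap\pa(c)=\lev(b)\cap\lev(c)$ is open in $\lev(b)$. It is cocompact by Propositions~\ref{prop:cocompact} and~\ref{prop:levi}, and so has finite index. If $c_1,\ldots,c_r\in A^+$ is a basis of $\fa$ then
\begin{equation}\label{eq:basis}
\lev(b)\cap\pa(c_1)\cap\cdots\cap\pa(c_r)=L_F.
\end{equation}
Thus $L_F$ has finite index in $\lev(b)$, and $P$ has finite index in $\pa(b)$.

Let $o$ be the base point of the compact space $G/P$. Call a point \textit{exceptional} if it lies in $\pa(c)o$ for some $c\in A^+$. We show that there are finitely many exceptional points. Fix $b\in A^+$, and choose $V$ tidy above for $b$ with $V\cap\pa(b)\subseteq P$. Then $Vo=V_+o$. For $v\in V_+$ the limit points of $b^{-j}vb^j$ lie in $V_0\subseteq P$, and so $b^{-j}vo\to o$. Thus $o$ is the only $b$-periodic point of $Vo$.

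Choose a compact set $D$ with $G=DP$, and an open subgroup $V'$ contained in $xVx^{-1}$ for all $x\in D$. An exceptional point has the form $xo$ with $x\in D\cap\pa(c)$ and $c\in A^+$. Some power of $xbx^{-1}$ lies in $P$, and $P$ has finite orbits on the exceptional points. So every exceptional point is periodic under $xbx^{-1}$. Therefore $xo$ is the only exceptional point in $V'xo\subseteq xVo$. As $V'$ has finitely many orbits on $G/P$, the assertion follows.

If $x\notin P$ then the set $\{c\in A^+\mid x\in\pa(c)\}$ does not span $\fa$. Indeed, for a basis $c_1,\ldots,c_r$ in $A^+$ we have $\bigcap\pa(c_i)=\con(c_1)L_F=P$, by (W2) and (\ref{eq:basis}). So if $b\in A^+$ avoids finitely many proper subspaces then $\pa(b)=P$ and $\lev(b)=L_F$.

Finally $G=\Theta^{n^2}P$ by Proposition~\ref{prop:cocompact}. Hence $P$ is generated by $P\cap\Theta^{2n^2+1}$, and so by the compact group $P\cap K$ and at most $|\Theta^{2n^2+1}/K|$ further elements. By (W4), $\Hom(L_F,\RR)$ embeds in $\Hom(P,\RR)$.
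\end{proof}

\smallskip

\noindent\textbf{Claim 2:} \textit{There is a torus $Z$ in $G$ with $L_Z=Z$.}

\begin{proof}
Call a torus $F$ in $G$ \textit{split} if the restriction map $\Hom(L_F,\RR)\to\Hom(F,\RR)$ is onto. The trivial group is split, and split tori have bounded rank by Claim~1. Let $F$ be a split torus of maximal rank $k$, and put $L=L_F$. Let $a_1,\ldots,a_k\in F$ represent a basis of $F/F_c$. They are almost central in $L$.

By Lemma~\ref{lem:central}(ii) there is an open commensurated torus $O=\langle V,a_1^m,\ldots,a_k^m\rangle$ in $L$. Since $L\in\scU$ we may choose $V$ large enough that $\scH(L,V)$ is PI. If $O$ has finite index then $F$ is cocompact in $L$. In this case $L$ is a torus by Lemma~\ref{lem:central}(iii), and we take $Z=L$.

Suppose that $O$ has infinite index. We find $b\in L$ and a homomorphism $\chi$ from $L'=L\cap\lev(b)$ to $\RR$ such that $\chi(b)\neq0$ and $\chi(O\cap L')=0$.

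\textit{Case 1: some element is not uniscalar in $L$.} Choose $b\in L$ such that the closure $J$ of $\con(b)\cap L$ is not compact. Let $\chi$ be the logarithm of the modulus of the conjugation action of $L'$ on $J$. Then $\chi(b)\neq0$ by (W5). The elements of $O$ are almost central in $L$, and so $\chi$ vanishes on $O\cap L'$.

\textit{Case 2: every element is uniscalar in $L$.} Then every closed subgroup of $L$ is unimodular. Let $f$, $Q$ and $\theta$ be given by Proposition~\ref{prop:character} for $(L,O)$, and choose $b\in Q$ with $\theta(b)\neq1$. The group $L'$ is open and cocompact in $L$, so $L'\cap Q$ is cocompact in $L'$. By unimodularity $L'/(L'\cap Q)$ has an invariant probability measure. Define
$$
\chi(g)=\int_{L'/(L'\cap Q)}\log\frac{f(x^{-1}go)}{f(x^{-1}o)}\,dx\qquad\text{for }g\in L',
$$
where $o$ is the base point of $L/O$. Invariance of the measure shows that $\chi$ is a homomorphism, and it clearly vanishes on $O\cap L'$. We have $f(x^{-1}b^jo)=\theta(b)^jf(b^{-j}x^{-1}b^jo)$. By (W6) the points $b^{-j}x^{-1}b^jo$ lie in a finite set when $x$ ranges over a compact subset of $L'$. So $\chi(b^j)-j\log\theta(b)$ is bounded, and $\chi(b)=\log\theta(b)\neq0$.

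In either case, (W1) gives a subgroup $V'\subseteq V$ which is tidy above for $b$ in $L$ and contains the compact normal subgroup of Lemma~\ref{lem:central}. By part (i) of that lemma there is a multiple $m'$ of $m$ such that each $a_i^{m'}$ normalises $V'$ and conjugates $b$ into $bV'$. By Lemma~\ref{lem:tidy}(ii) we have $a_i^{m'}\in V'L'V'$. So there are elements $a_i'\in V'a_i^{m'}\cap L'$. They lie in $O$. Moreover $\lev(a_i')=\lev(a_i)$, since $a_i'^{\,j}\in V'a_i^{m'j}$ for all $j$.

The elements $a_1',\ldots,a_k',b$ are almost central in $L'$. Applying Lemma~\ref{lem:central}(ii) to them gives a torus $F'$ of rank at most $k+1$ with $L_{F'}=L'$. Choose $\chi_1,\ldots,\chi_k\in\Hom(L,\RR)$ dual to $a_1,\ldots,a_k$. The matrix of values of $\chi_1,\ldots,\chi_k,\chi$ on $a_1',\ldots,a_k',b$ is triangular and nonsingular. Thus $F'$ is split of rank $k+1$, a contradiction.
\end{proof}

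From now on the notation of Section~\ref{sect:tori} refers to the torus $Z$. For a surjective homomorphism $\alpha:A\to\ZZ$ put
$$
L_\alpha=P_{\{\alpha=0\}},\qquad B_\alpha=P_{\{\alpha\geq0\}}.
$$
Then $L_\alpha\in\scU$. If $\alpha(c)>0$ then $B_\alpha=L_\alpha\cap\pa(c)$ and $Z=L_\alpha\cap\lev(c)$. In particular $B_\alpha$ is cocompact in $L_\alpha$, and $B_\alpha=JZ$, where $J$ is the closure of $\con(c)\cap L_\alpha$.

Call $\alpha$ a \textit{root} if $B_\alpha\neq Z$, or equivalently if $J$ is not compact. In this case $Z$ is not cocompact in $L_\alpha$, by (W4), and so $-\alpha$ is a root too. Also $\delta_J$ is nontrivial, and is trivial on $\ker\alpha$. So $\alpha$ is proportional to an element of $\Psi$, and there are finitely many roots. A \textit{chamber} is the closure of a component of the complement of the root hyperplanes in $\fa$.

If two cells are adjacent along a hyperplane which is not a root hyperplane, then (\ref{eq:levi}) shows that they define the same group $\con(b)Z$. Hence $P_C=P_{C'}$ for every cell $C'$ in a chamber $C$. It follows that (\ref{eq:levi}) holds for chambers as well.

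\bigskip

\noindent\textbf{Claim 3:} \textit{For each root $\alpha$ the group $L_\alpha$ acts on a thick locally finite tree $T_\alpha$, and is $2$-transitive on its ends. The groups $B_\alpha$ and $B_{-\alpha}$ are the stabilisers of two ends. An element $n_\alpha\in L_\alpha$ exchanging these ends normalises $Z$, and acts on $\fa$ as a reflection in $\ker\alpha$.}

\begin{proof}
Put $L=L_\alpha$ and choose $c\in Z$ with $\alpha(c)=1$. Let $J$ be as above, and let $Z_\alpha$ be the kernel of $\alpha$ in $Z$. Its elements are almost central in $L$.

By (W4) there is a compact open subgroup $J_1$ of $J$ containing $J\cap Z$ with $J=\bigcup c^{-j}J_1c^j$. By (W6) its conjugates under the elements $zc^j$, with $z\in Z_\alpha$ and $j\geq0$, have bounded union. So by (W4) they generate a compact open subgroup $J_0$ of $J$. Put $D=J_0Z_\alpha$. Then $cDc^{-1}$ is a proper subgroup of finite index in $D$, and
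$$
B_\alpha=\Big(\bigcup_{j\geq0}c^{-j}Dc^j\Big)\rtimes\langle c\rangle
$$
is an ascending HNN extension. Its Bass--Serre tree $T'$ is thick and locally finite. The group $B_\alpha$ fixes the repelling end $\xi_\alpha$ of $c$. It is transitive on the other ends, because the compact group $J_0$ is transitive on each level of the subtree below the base vertex.

Lemma~\ref{lem:central}(ii), applied to a basis of $\ker\alpha$, gives an open commensurated torus $O$ in $L$. Give $Y=L/O$ the structure of an invariant connected locally finite graph. The group $B_\alpha$ has finitely many orbits on $Y$. Its open subgroups $O\cap B_\alpha$ and $D$ contain a common cocompact subgroup, and so they are commensurable. Therefore $Y$ and $T'$ are $B_\alpha$-equivariantly quasi-isometric.

Apply (B1) to the closure of the image of $L$ in $\Aut(Y)$. Pass to the minimal invariant subtree and suppress the vertices of valency $2$. This gives a thick tree $T_\alpha$ whose vertex stabilisers in $L$ are commensurable with $O$, and whose ends are identified with those of $T'$. So $B_\alpha$ fixes $\xi_\alpha$ and is transitive on the other ends. By symmetry the same holds for $B_{-\alpha}$ and the attracting end $\xi_{-\alpha}$ of $c$. Thus $L$ is $2$-transitive on the ends.

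Let $H$ be the subgroup of $L$ fixing both $\xi_{\alpha}$ and $\xi_{-\alpha}$, and let $E$ be the subgroup fixing the line between them pointwise. Then $Z_\alpha$ is cocompact in $E$, and so $E$ is a torus by Lemma~\ref{lem:central}(iii). By (\ref{eq:fix}) the group $H$ acts trivially on $E/E_c$. As $H/E$ is cyclic, $H/E_c$ is abelian. Hence $H\subseteq L\cap\lev(c)=Z$, and so $H=Z$. It follows that $B_{\pm\alpha}$ is the full stabiliser of $\xi_{\pm\alpha}$, and that $n_\alpha$ normalises $Z$ with $n_\alpha^2\in Z$. The element $n_\alpha$ fixes $\ker\alpha$ pointwise by (\ref{eq:fix}), and it changes the sign of $\alpha$ because it reverses the line.
\end{proof}

Fix a chamber $C$, and call a root \textit{simple} if it is nonnegative on $C$ and its kernel is a wall of $C$. Let $B=P_C$. Let $N$ be generated by $Z$ and the $n_\alpha$ with $\alpha$ simple, and put $G'=\langle B,N\rangle$.

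\bigskip

\noindent\textbf{Claim 4:} \textit{The group $G'$ is open of finite index in $G$, and $(B,N)$ is a Tits system in $G'$. Its Weyl group $W=N/Z$ is a finite reflection group on $\fa$, simply transitive on the chambers. Its parabolic subgroups are closed and cocompact.}

\begin{proof}
For $w\in N$ we have $wP_\sigma w^{-1}=P_{w\sigma}$. So $N$ permutes the roots and the chambers. By (\ref{eq:fix}) the group $W$ acts faithfully on $\fa$, and $B\cap N=Z$.

Let $\alpha$ be simple and put $s=n_\alpha$. Choose $b\in A$ in the relative interior of the corresponding face of $C$. Then $B=\con(b)B_\alpha$ by (\ref{eq:levi}), and $s\in\lev(b)$ normalises $\con(b)$. So $sBw\subseteq BsB_\alpha w$ for $w\in N$. If $\alpha\geq0$ on $wC$ then $B_\alpha\subseteq wBw^{-1}$, and so $sBw\subseteq BswB$. Otherwise $B_{-\alpha}\subseteq wBw^{-1}$. By Claim~3 we have $L_\alpha=B_\alpha B_{-\alpha}\cup B_\alpha s$, and so
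$$
sBw\subseteq BL_\alpha w\subseteq BwB\cup BswB.
$$
Also $sBs^{-1}\not\subseteq B$, since it contains $B_{-\alpha}$ while $B\cap B_{-\alpha}=P_\fa=Z$. Thus $(B,N)$ is a Tits system.

Each $n_\alpha$ with $\alpha$ simple maps $C$ to the adjacent chamber, and so $W$ is transitive on the chambers. If $wC=C$ then $w$ normalises $B$, and so $w\in B\cap N=Z$. Hence $W$ is finite, and its reflecting hyperplanes are the root hyperplanes.

The group $G'$ contains $P_C$ and $P_{-C}$. By Claim~1 these are $\pa(b)$ and $\pa(b^{-1})$ for a suitable $b$. So $G'$ is cocompact, and it is open by (W1). Finally let $\sigma$ be a face of $C$. The closed group $P_\sigma\cap G'$ contains $B$. By (\ref{eq:fix}) it contains $n_\alpha$, for $\alpha$ simple, exactly when $\alpha(\sigma)=0$. So these groups are all the standard parabolic subgroups.
\end{proof}

Let $\Delta$ be the thick spherical building of this Tits system, with irreducible factors $\Delta_1,\ldots,\Delta_m$. We identify the chambers of its standard apartment $\Sigma$ with the chambers $C'$ of $\fa$, the stabiliser of $C'$ being $P_{C'}$. Let $\tau\subseteq\ker\beta$ be a panel of $C'$, with $\beta\geq0$ on $C'$, and let $c\in A$ lie in the relative interior of $\tau$. The stabiliser of $\tau$ is $P_\tau=\con(c)L_\beta$, while $P_{C'}=\con(c)B_\beta$. Therefore:
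\begin{equation}\label{eq:panel}
\text{$\con(c)$ fixes all chambers on $\tau$, and $L_\beta$ permutes them as it does the ends of $T_\beta$.}
\end{equation}

\smallskip

\noindent\textbf{Claim 5:} \textit{Each $\Delta_i$ is the building at infinity of a building $X_i$ as in Theorem~\ref{thm:main}(a), and the action of $G'$ on $\Delta_i$ is induced by an action on $X_i$.}

\begin{proof}
Let $\alpha$ be a root, and let $\tau_1,\ldots,\tau_l$ be the interior panels of the half-apartment $\{\alpha\geq0\}$ of $\Sigma$. Choose $c_j\in A$ in the relative interior of $\tau_j$, so that $\alpha(c_j)>0$. Let $R_j$ be the subgroup of $B_\alpha$ fixing all chambers on $\tau_1,\ldots,\tau_j$, with $R_0=B_\alpha$. It is closed and normalised by $Z$. Apply (W2) to $c_j$ acting on $R_{j-1}\subseteq\pa(c_j)$. Using (\ref{eq:panel}) we obtain
$$
R_{j-1}=(R_{j-1}\cap\con(c_j))(R_{j-1}\cap Z)\subseteq R_jZ.
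$$
Hence $B_\alpha=R_lZ$. Consider a boundary panel of the half-apartment. By (\ref{eq:panel}), $B_\alpha$ is transitive on those chambers on this panel which lie outside the half-apartment, and $Z$ fixes one of them. So $R_l$ is transitive on them, and hence on the apartments containing the half-apartment. Thus each $\Delta_i$ of rank at least $2$ is Moufang.

Such a $\Delta_i$ is infinite by (\ref{eq:panel}). It is compact and totally disconnected by Claim~4, since its vertex sets are coset spaces of parabolic subgroups and its set of chambers is a continuous image of $G'/B$. So (B2) provides $X_i$ and an action of $G'$ on it. We check that this action is continuous. A vertex of $X_i$ is the intersection of the apartments containing it, and these correspond to a closed set of pairs of chambers of $\Delta_i$. So its stabiliser in $G'$ is closed. This stabiliser has countable index, and is therefore open by Baire's theorem.

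Now suppose that $\Delta_i$ has rank $1$, with simple root $\alpha$, and let $H$ be the kernel of the action of $G'$ on $\Delta_i$. By (\ref{eq:panel}), $\Delta_i$ is the set of ends of $T_\alpha$, and $\con(c)\subseteq H$ whenever $c$ is in the relative interior of a panel in $\ker\alpha$. Every root $\beta\neq\pm\alpha$ is positive on some such $c$, and so $B_\beta\subseteq HZ$. Hence $L_\beta=\langle B_\beta,B_{-\beta}\rangle\subseteq HZ$. Also $B\subseteq HB_\alpha$ by (\ref{eq:levi}). Therefore $G'=HL_\alpha$. So $G'/H\cong L_\alpha/(H\cap L_\alpha)$ acts on $X_i=T_\alpha$.
\end{proof}

Let $X=X_1\times\cdots\times X_m$, and let $G_0$ be the type preserving subgroup of $G'$. It is open of finite index. Let $\bA$ be the apartment of $X$ with boundary $\Sigma$, and write $x+C'$ for the sector at $x\in\bA$ in the direction of a chamber $C'$. Let $\fa_0\subseteq\fa$ be the common kernel of the roots, which is a rational subspace, and let $Z_0$ be the preimage of $A\cap\fa_0$ in $Z$.

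\bigskip

\noindent\textbf{Claim 6:} \textit{There is a homomorphism $\psi:G_0\to\fa_0$, with image a lattice, whose kernel acts properly and strongly transitively on $X$.}

\begin{proof}
The group $Z$ fixes $\Sigma$, and so each $c\in Z$ acts on $\bA$ as a translation $t(c)$. An element of $G'$ fixing $\bA$ pointwise lies in $P_C\cap P_{-C}=Z$. For a root $\alpha$ let $\tilde\alpha$ be a linear form on the translations of $\bA$ which defines the same half-apartment of $\Sigma$.

Suppose that $\alpha(c)>0$, and choose $u\in\con(c)\cap L_\alpha$ outside $Z$. For each $x\in\bA$ the element $u$ fixes $x-jt(c)$ for all large $j$. It also fixes the chambers of $\Sigma$ on which $\alpha\geq0$, and hence the sectors at $x-jt(c)$ in their directions. If $\tilde\alpha(t(c))\geq0$ then one of these sectors contains $x$. So $u$ would fix all of $\bA$, a contradiction. Thus $\tilde\alpha\circ t$ is a negative multiple of $\alpha$. In particular $\ker t=Z_0$.

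Fix $b\in A$ in the interior of $C$. Then $B=\con(b)Z$, and $t(b)$ points into the interior of the chamber $-C$. Each element of $\con(b)$ fixes a sector of $\bA$ in the direction $C$.

\textit{Step 1: $Z_0$ is cocompact in the stabiliser $G'_x$ of each $x\in\bA$.} Since $B$ is cocompact and $G'_x$ is open, $B_x$ is cocompact in $G'_x$. If $uz\in B_x$ with $u\in\con(b)$ and $z\in Z$, then $z$ fixes a sector, and so $z\in Z_0$. It remains to show that $J_x$ is compact, where $J=\ocon(b)$. Let $J_0=U\cap J$ with $U$ tidy for $b$. If $J_x$ is unbounded then by (W4) there are $u_i\in J_x$ and $j_i\to\infty$ with
$$
v_i=b^{j_i}u_ib^{-j_i}\in J_0\setminus bJ_0b^{-1}.
$$
The element $v_i$ fixes the sector $x+j_it(b)+C$, and these sectors exhaust $\bA$. So a limit point of $(v_i)$ lies in $J\cap Z\subseteq bJ_0b^{-1}$. This is impossible, because $bJ_0b^{-1}$ is open in $J$.

\textit{Step 2: the group $G^+$ generated by the $G'$-conjugates of $\con(b)$ is strongly transitive on $X$.} Its generators fix sectors, and so $G^+\subseteq G_0$. The group $\con(b)$ is transitive on the apartments having $C$ at infinity. So any two apartments sharing a sector are related by an element of $G^+$ which fixes a subsector, and which therefore fixes their intersection pointwise. Given any two apartments, there is a third sharing a sector with each. Thus $G^+$ is transitive on apartments. By thickness each wall of $\bA$ bounds three half-apartments, two of them in $\bA$, such that the union of any two is an apartment. Composing the three resulting maps gives the reflection of $\bA$ in this wall. So the stabiliser of $\bA$ in $G^+$ is transitive on its chambers.

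\textit{Step 3: construction of $\psi$.} The group $P_{\fa_0}$ contains $B$ and all the $n_\alpha$, and so the elements of $Z_0$ are almost central in $G'$. For $x\in\bA$, Step~1 and Lemma~\ref{lem:central}(iii) show that $(G_0)_x$ is a torus with $Z_0$ cocompact in it. Hence the natural map $Z_0\to\fa_0$ extends uniquely to a homomorphism $\psi_x:(G_0)_x\to\fa_0$. Its kernel is compact and its image is a lattice. By uniqueness these maps are compatible with inclusions of stabilisers.

By Step~2 a closed chamber of $\bA$ is a strict fundamental domain for $G_0$ on the simply connected complex $X$. So $G_0$ is the direct limit of the stabilisers of the faces of this chamber \cite[II.12.21]{BH}, and the $\psi_x$ extend to a homomorphism $\psi:G_0\to\fa_0$. It is continuous, since the stabilisers are open. By (W4) the group $G^+$ is generated by elements of compact subgroups, and so $G^+\subseteq\ker\psi$. Thus $\ker\psi$ is strongly transitive, and $\psi(G_0)=\psi((G_0)_x)$ is a lattice. The stabilisers in $\ker\psi$ are conjugate to the compact groups $\ker\psi_x$, and so the action of $\ker\psi$ is proper.
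\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Let $x$ be the special vertex and let $Y$ be the set of vertices of its type. The map $g\mapsto(gx,\psi(g))$ identifies $G_0/K_0$ with $Y\times\ZZ^d$. By strong transitivity of $\ker\psi$, the $G_0$-orbit of a pair $((y,u),(y',u'))$ is determined exactly by $u'-u$ and the Weyl distance from $y$ to $y'$. So $\scH(G_0,K_0)$ is the tensor product of $\CC[\ZZ^d]$ with the algebra of Weyl distance operators on $Y$. The latter is $\scH^{I_1}\otimes\cdots\otimes\scH^{I_m}$, and its factors are commutative by \cite[Theorem~2.1]{APV}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The listed groups are uniformly admissible by \cite{Be} and \cite[Theorem~A]{HM}. Conversely, let $G$ be uniformly admissible. Simplicity gives $G=G_0$ and $d=0$. So $m\geq1$, and $G$ is a closed subgroup of $\Aut(X)$.

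Suppose that $m\geq2$, and consider the group $R_l$ of Claim~5 for a root of $\Delta_2$. It acts nontrivially on $\Delta_2$. It fixes an apartment of $\Delta_1$ and all adjacent chambers, and so acts trivially on $\Delta_1$ by Tits' rigidity theorem \cite[Chapter~5]{AB}. This contradicts simplicity, and so $m=1$.

If $X$ is a tree we are done. Otherwise each root group is simply transitive on the apartments containing its half-apartment \cite[Chapter~7]{AB}, and so Claim~5 shows that $G$ contains all the root groups. They generate the image of $\mathbf{G}(k)$, with $\mathbf{G}$ simply connected \cite[Theorem~I.2.3.1]{Ma}. This is a closed normal subgroup of $\Aut(X)$, and so it equals $G$.
\end{proof}

\begin{appendix}

\section{Appendix}

In the two lemmas below $G$ is any second countable t.d.l.c.\ group.

\subsection{Subgroups that are tidy above}

The first two parts of the following lemma are essentially contained in \cite{Mol} and \cite{CRW}.

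\begin{lemma}\label{lem:tidy}
Let $a\in G$ and let $V$ be tidy above for $a$.
\begin{enumerate}
\item[(i)] $(VaV)^m=Va^mV$ for all $m\geq1$.
\item[(ii)] If $h,h'\in VaV$ and $xhx^{-1}=h'$ then $x\in V\lev(a)V$.
\item[(iii)] Suppose that, as $m\to\infty$ through an infinite set of integers, $x_m\to x$ and $a^{-m}x_ma^m$ remains bounded. Then $x\in\pa(a^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $g_0V,\ldots,g_mV$ a \textit{path} if $g_j^{-1}g_{j+1}\in VaV$ for all $j$. We have $VaV=V_-aV$, and $a^mV_-a^{-m}$ fixes $a^jV$ for all $j\leq m$. So by induction every path is a translate of $V,aV,\ldots,a^mV$. This proves (i).

By compactness it follows that there are $y,y'\in V$ with $h^jV=ya^jV$ and $h'^jV=y'a^jV$ for all $j\in\ZZ$. The equation $xh^j=h'^jx$ gives $a^{-j}(y'^{-1}xy)a^j\in VxV$ for all $j$. So $y'^{-1}xy\in\lev(a)$, proving (ii).

For (iii) we may assume that $c_m=a^{-m}x_ma^m$ converges. Choose $j<m$ so large that $x_j\in Vx$, $x_j^{-1}x_m\in V$ and $c_mc_j^{-1}\in V$. With $g=a^{-j}x_j$ we have
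$$
g\,(x_j^{-1}x_ma^{m-j})\,g^{-1}=a^{m-j}c_mc_j^{-1}.
$$
Since $V$ is tidy above for $a^{m-j}$, part (ii) gives $x_j\in a^jV\lev(a)V$. Now $a^jV=a^jV_-V_+\subseteq V\pa(a^{-1})$, and so $x\in V\pa(a^{-1})V$. By (W1) we may take $V$ arbitrarily small, and $\pa(a^{-1})$ is closed.
\end{proof}

\subsection{Almost central elements}

\begin{lemma}\label{lem:central}
Let $a_1,\ldots,a_k$ be almost central in $G$. There is a compact normal subgroup $C$ of $G$ such that (i) and (ii) hold for every compact open subgroup $V\supseteq C$.
\begin{enumerate}
\item[(i)] For each finite set $Y\subseteq G$ there is $m\geq1$ such that every $a_i^m$ normalises $V$ and satisfies $a_i^mya_i^{-m}\in yV$ for all $y\in Y$. The same then holds for all multiples of $m$.
\item[(ii)] For a suitable $m\geq1$ the group $O=\langle V,a_1^m,\ldots,a_k^m\rangle$ has $V$ as a normal subgroup with abelian quotient. It is a commensurated torus consisting of almost central elements.
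\item[(iii)] If $G$ has a cocompact torus consisting of almost central elements then $G$ is a torus.
\end{enumerate}
\end{lemma}

\begin{proof}
By (W3) the element $a_i$ normalises some compact open subgroup. Let $C_i$ be the intersection of all such subgroups $U$. Conjugation by $a_i$ has finite orbits on $G/U$. So for $x\in G$ the group $xUx^{-1}$ has finitely many conjugates under $\langle a_i\rangle$, and their intersection contains $C_i$. Thus $C_i$ is normal. Put $C=C_1\cdots C_k$. By compactness any $V\supseteq C$ contains one of these subgroups $U$, for each $i$. A power of $a_i$ fixes the finitely many cosets of $U$ in $V\cup YU$, and (i) follows.

For (ii), first choose $m_0$ such that each $a_i^{m_0}$ normalises $V$. Then apply (i) with $Y=\{a_1^{m_0},\ldots,a_k^{m_0}\}$, taking $m$ to be a multiple of $m_0$. The group $O/V$ is finitely generated abelian, and so $O$ is a torus. We have $L_O=G$, because the $a_i^m$ generate $O/O_c$. If $x\in G$ then by (i) there is a multiple $m'$ of $m$ with $x^{-1}a_i^{m'}x\in O$ for all $i$. So $O\cap xOx^{-1}$ is open and cocompact in $O$, and hence has finite index.

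For (iii), apply (ii) to representatives of a basis of the given torus. The resulting $O$ has finite index in $G$, and its normal core $O'$ is a torus consisting of almost central elements. By (\ref{eq:fix}) the group $O'/O'_c$ is central in $G/O'_c$. A finitely generated group whose centre has finite index has a finite normal subgroup with free abelian quotient, by Schur's theorem. Thus $G$ is a torus.
\end{proof}

\end{appendix}

\end{document}
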